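# Beyond the square-root barrier for class numbers and half-integral weight forms modulo ℓ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell$ be an odd prime. We prove a gap theorem for nonzero modular forms of half-integral weight modulo $\ell$. Either the form is supported on finitely many square classes, as a theta series is, and has $\asymp\sqrt X$ nonzero coefficients up to $X$, or it has at least $\sqrt X\exp(c\log X/\log\log X)$ of them. This gives lower bounds exceeding $\sqrt X$ for the number of imaginary quadratic class numbers prime to $\ell\ge5$, and for the number of partition numbers prime to $\ell\ge3$.

## 1. Introduction

### Known results

Cheng, Duncan and Mertens [CDM] classify optimal modules for cyclic groups of prime order, and deduce finiteness of rational points on twists of quotients of $J_0(N)$. Both results depend on imaginary quadratic fields whose class number $h(D)$ is prime to a given prime $\ell$. How many such fields are there?

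The Cohen–Lenstra heuristics predict a positive proportion, which is known for $\ell=3$ [DH]. For $\ell\ge5$ the best lower bound for the number with $|D|\le X$ has been the 1999 bound of Kohnen and Ono [KO],
$$\gg \sqrt X/\log X .$$
Later work added local conditions [Br, Wi, Be, BRR] or changed the base field [Ho], without improving this order of magnitude.

Class numbers are coefficients of forms of weight $3/2$. Bellaïche, Green and Soundararajan [BGS] proved that a weakly holomorphic form of half-integral weight that is nonzero modulo an odd prime has $\gg\sqrt X/\log\log X$ nonzero coefficients up to $X$. They suggested that $\gg\sqrt X$ should always hold. Theta series have only $O(\sqrt X)$ nonzero coefficients, so $\sqrt X$ is a natural barrier (see [ABR, §1]). For the parity of the partition function, Wang [Wa] recently obtained $X^{3/4-o(1)}$, using identities special to characteristic 2.

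### New results

We pass the barrier for every odd $\ell$ and every form for which this is possible. Put
$$\mathcal L(X)=2^{\log X/\log\log X}.$$
This function grows faster than every power of $\log X$.

**Theorem 1.** *Let $\ell\ge5$ be prime and $\varepsilon>0$. Let $\mathcal F$ be the set of negative fundamental discriminants $D$ with $\ell\nmid h(D)$.*

*(a) For all large $X$, $\displaystyle\sum_{D\in\mathcal F,\ |D|\le X}|D|^{-1/2}\ge\mathcal L(X)^{1/4-\varepsilon}$.*

*(b) There are arbitrarily large $X$ with $\#\{D\in\mathcal F:|D|\le X\}\ge\sqrt X\,\mathcal L(X)^{1/4-\varepsilon}$.*

*(c) For all large $X$, at least $\sqrt X\,\mathcal L(X)^{1/4-\varepsilon}$ discriminants $-X\le D<0$, not necessarily fundamental, satisfy $\ell\nmid h(D)$.*

*Parts (a) and (b) remain true if the splitting types of finitely many primes are prescribed, provided one imaginary quadratic field other than $\mathbb Q(\sqrt{-\ell})$ has these types and has class number prime to $\ell$.*

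For the sum in (a), the Kohnen–Ono bound gives only $\gg\log\log X$.

The last assertion covers the discriminants used in [CDM, Theorem 4.2.1], where a prime $N\equiv1\pmod\ell$ must be inert. The required field is $\mathbb Q(i)$ if $N\equiv3\pmod 4$, and is supplied by [Wi, Theorem A] otherwise.

For the general theorem, let $f=\sum a(n)q^n$ be a weakly holomorphic modular form of weight $k\in\frac12+\mathbb Z$ on $\Gamma_1(N)$, where $4\mid N$. Assume its coefficients are integers of a number field. Let $\lambda$ be a prime above an odd prime $\ell$, and put
$$S=\{n:a(n)\not\equiv0 \bmod\lambda\},\qquad S(X)=\#\{n\in S:n\le X\}.$$
A *square class* is a coset of $\mathbb Q^{\times2}$ in $\mathbb Q^\times$.

**Theorem 2.** *Suppose $S\neq\emptyset$.*

*(i) If $S$ meets only finitely many square classes, then $S(X)\asymp\sqrt X$.*

*(ii) Otherwise $S(X)\ge\sqrt X\,\mathcal L(X)^{1/8-o(1)}$ as $X\to\infty$. If $f$ is holomorphic at the cusps, $1/8$ may be replaced by $1/4$.*

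*Case (ii) occurs exactly when some $n\in S$ has odd valuation at a prime not dividing $N\ell$.*

In particular, the bound $S(X)\gg\sqrt X$ suggested in [BGS] holds for all odd $\ell$.

**Corollary 3.** *For every odd prime $\ell$, the partition function satisfies*
$$\#\{n\le X:\ell\nmid p(n)\}\ge\sqrt X\,\mathcal L(X)^{1/8-o(1)}.$$

Indeed, $1/\eta(24\tau)=\sum p(n)q^{24n-1}$ has level $576$, and its set $S$ contains the primes $23$ and $47$.

We do not improve the exponent $1/2$ by a constant. Also, Theorem 1(b), unlike the other bounds, is proved only for an unbounded set of $X$.

### The method

Let $L$ be a product of $r$ primes, and fix the $r$ Legendre symbols $(\frac np)$ for $p\mid L$. This selects about $L/2^r$ residue classes modulo $L$. The corresponding pieces of $f$ nearly span a representation of $\mathrm{SL}_2(\mathbb Z/L)$.

We split these pieces further, modulo auxiliary primes, to obtain a square matrix whose determinant is nonzero modulo $\lambda$. The determinant is modular, so it cannot vanish to high order. For holomorphic $f$ this forces about $L/2^r$ elements of $S$ below roughly $L^2/2^r$.

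A theta series realizes only boundedly many sign patterns. We show that in case (ii) all $2^r$ patterns occur, for suitable $L$. Summing over them gains a factor $2^{r/2}$ over the square root.

## 2. Preliminaries

Let $\mathcal O\subset\overline{\mathbb Q}$ be a valuation ring above $\lambda$, with residue field $\mathbb F=\overline{\mathbb F}_\ell$. All forms below have coefficients in number fields. A Laurent series $g$ in a fractional power of $q$ is *integral* if its coefficients lie in $\mathcal O$. We then write $\bar g$ for its reduction and $\operatorname{ord}g$ for the least exponent occurring in $\bar g$. Implied constants may depend on $f$ and $\lambda$. We write $\mathbf e(z)=e^{2\pi iz}$.

Let $\theta=\sum_{n\in\mathbb Z} q^{n^2}$, which has no zeros on the upper half-plane. For $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma_1(4)$ put, as in [Sh],
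$$J(\gamma,\tau)=\frac{\theta(\gamma\tau)}{\theta(\tau)}=\Big(\frac CD\Big)(C\tau+D)^{1/2},\qquad g|\gamma=J(\gamma,\tau)^{-2k}g(\gamma\tau).$$
For other $\gamma\in \mathrm{SL}_2(\mathbb Z)$ we use any branch of $(C\tau+D)^{-k}$.

We use the $q$-expansion principle of Deligne and Rapoport [DR, VII, Cor. 3.12]. Its extension to the forms considered here is explained in [ABR, §2].

**(QP)** *Let $g$ be an integral weakly holomorphic form of weight in $\frac12\mathbb Z$ on $\Gamma(R)$. Let $\ell^\nu\parallel R$ and $\gamma\in\Gamma_0(\ell^\nu)$. Then $g|\gamma$ is integral, and $\overline{g|\gamma}=0$ if and only if $\bar g=0$.*

Put $x=1/j\in q+q^2\mathbb Z[[q]]$. The next lemma is a form of Sturm's bound [St].

**Lemma 4.** *Let $\phi$ be an integral meromorphic modular function on $\Gamma_1(R)$ with $\bar\phi\ne0$. Then $\operatorname{ord}\phi\le\deg\phi$, the number of poles of $\phi$ on $X_1(R)$.*

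*Proof.* We may assume $\operatorname{ord}\phi>0$. There is a nonzero polynomial relation $\Psi(\phi,x)=0$ of degree at most $\deg\phi$ in $x$. By linear algebra and scaling, we may take $\Psi$ over $\mathcal O$ with $\bar\Psi\neq0$. Reduce the relation and cancel the largest possible power of $\bar\phi$. This gives $\Psi_0(\bar x)=\bar\phi\,\Psi_1(\bar\phi,\bar x)$, where $\Psi_0\ne0$ has degree at most $\deg\phi$. Now compare orders. ∎

The invariance in the next lemma is due to Radu [Ra].

**Lemma 5.** *The series $f_{b,R}=\sum_{n\equiv b\ (R)}a(n)q^n$ is a weakly holomorphic form on $\Gamma_1(NR^2)$, holomorphic if $f$ is. If $n\in S$, $u\equiv1\pmod N$ and $(u,R)=1$, then $S$ contains some $n'\equiv u^2n\pmod R$ with $|n'|\ll R^6$.*

*Proof.* Take $\gamma\in\Gamma_0(NR^2)$ with $A\equiv u\pmod{NR^2}$. For $s\in\mathbb Z$, the matrix
$$\begin{pmatrix}1&s/R\\0&1\end{pmatrix}\gamma\begin{pmatrix}1&-D^2s/R\\0&1\end{pmatrix}$$
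lies in $\Gamma_1(N)$ and has bottom row $(C,\,D-CD^2s/R)$. Its Kronecker symbol equals $(\frac CD)$, because the conductor of $(\frac C\cdot)$ divides $C/R^2$. Hence $f(\tau+s/R)|\gamma=f(\tau+D^2s/R)$. Fourier inversion gives $f_{b,R}|\gamma=f_{u^2b,R}$.

The case $u=1$ gives the first assertion. In general, (QP) shows that $\bar f_{u^2n,R}\neq0$.

The function $f_{u^2n,R}/\theta^{2k}$ has poles only at cusps. It grows there at most like $|q|^{-O(R^2)}$, since $\tau\mapsto\tau+s/R$ is given by an integer matrix of determinant $R^2$. The index of $\Gamma_1(NR^2)$ is $O(R^4)$, so Lemma 4 gives the bound. ∎

**Lemma 6** (compare [Br]). *The set $S$ meets infinitely many square classes if and only if some $n_1\in S$ has odd valuation at a prime $p\nmid N\ell$.*

*Proof.* Necessity is clear. For the converse, suppose that $S$ meets only the distinct classes of $n_1,\dots,n_s$. For $i>1$ choose an odd prime $p_i$ with $(\frac{n_1n_i}{p_i})=-1$. Restrict $f$ to $n\equiv n_1\pmod{\prod p_i}$, and enlarge $N$ accordingly. The level stays prime to $p$, and now $p$ divides every element of $S$.

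Let $g(\tau)=f(\tau/p)$. For $\gamma\in\Gamma_1(N)$ with $p\mid B$ we have $g|\gamma=(\frac Dp)g$. By (QP), $\Gamma_1(N)$ acts on the reductions of the translates of $g$, through $\mathrm{SL}_2(\mathbb F_p)$.

The lower unipotent matrices fix $\bar g$. So do the upper ones, since $\bar g$ has integer exponents. These matrices generate $\mathrm{SL}_2(\mathbb F_p)$. But some diagonal matrix sends $\bar g$ to $-\bar g\ne\bar g$, a contradiction. ∎

### Normalization

In §§3–5 we assume that $S$ meets infinitely many square classes. Take $n_1$ as in Lemma 6, and restrict $f$ to $n\equiv n_1$ modulo a high power of $\ell$. By Lemmas 5 and 6 we may assume:

**(N1)** $\ell\mid N$, and all elements of $S$ have the same finite $\ell$-adic valuation.

Write $\Gamma=\Gamma_1(N)$ and $\ell^\nu\parallel N$. Call $\gamma\in\mathrm{SL}_2(\mathbb Z)$ *good* if it lies in $\Gamma_0(\ell^\nu)$, and *bad* otherwise. The form $\Delta(\tau)^{\ell^\nu}/\Delta(\ell^\nu\tau)$ is congruent to $1$ modulo $\ell$, and it vanishes at $\gamma\infty$ for every bad $\gamma$. Multiplying $f$ by a power of it, as in [Tr], we may also assume:

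**(N2)** $f|\gamma$ is bounded at $i\infty$ for every bad $\gamma$.

Let $\alpha$ be an upper triangular integer matrix with positive diagonal entries prime to $\ell$. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$ write $\alpha\gamma=\gamma_\alpha\alpha'$, with $\gamma_\alpha\in\mathrm{SL}_2(\mathbb Z)$ and $\alpha'$ of the same kind. Then $\gamma_\alpha$ is good exactly when $\gamma$ is, and for any form $g$,
$$(g\circ\alpha)|\gamma=(\text{a unit of }\mathcal O)\cdot(g|\gamma_\alpha)\circ\alpha'.\tag{1}$$

## 3. Residue classes and sign patterns

Let $M$ be a product of distinct primes $p\equiv1\pmod N$, and put $\chi_p=(\frac\cdot p)$. Define additive characters $\psi_p$ of $\mathbb F_p$ by $\mathbf e(s/M)=\prod_{p\mid M}\psi_p(s)$. Put $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $t=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

Let $I_p$ be the right $\mathcal O[\mathrm{SL}_2(\mathbb F_p)]$-module induced from the character $\chi_p(D)$ of the upper triangular subgroup. It has a basis consisting of its generator $v_\infty$ and the vectors $v_s=v_\infty wt^s$, $s\in\mathbb F_p$. A second basis is
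$$\hat v_\infty=v_\infty,\qquad\hat v_b=p^{-1}\sum_s\psi_p(-bs)v_s\quad(b\in\mathbb F_p).$$

The form $f(M\tau)$ transforms under $\Gamma\cap\Gamma_0(M)$ by the character $(\frac DM)$, and $\Gamma$ surjects onto $\mathrm{SL}_2(\mathbb Z/M)$. So there is a $\Gamma$-equivariant map $\Phi$ from $\bigotimes_{p\mid M}I_p$ to modular forms, with $\Phi(\otimes v_\infty)=f(M\tau)$.

For $M=ed$ and $s\in\mathbb Z$ we have
$$\Phi\Big(\bigotimes_{p\mid e}v_\infty\otimes\bigotimes_{p\mid d}v_s\Big)=\Big(\frac de\Big)d^{-k}f\Big(\frac{e(\tau+s)}d\Big).\tag{2}$$
To check this, take $\gamma\equiv1\pmod{Ne}$ with $\gamma\equiv w\pmod d$ and $C,D>0$. Then $M\gamma\tau=\gamma'(e\tau/d)$, where $\gamma'=\left(\begin{smallmatrix}dA&eB\\C/e&D/d\end{smallmatrix}\right)\in\Gamma$. The two multipliers differ by
$$\Big(\frac{C/e}{D/d}\Big)\Big(\frac CD\Big)=\Big(\frac Cd\Big)\Big(\frac e{D/d}\Big)=\Big(\frac de\Big).$$
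This proves (2) for $s=0$, and applying $t^s$ gives the general case.

The matrices $\left(\begin{smallmatrix}e&es\\0&d\end{smallmatrix}\right)$ with $ed=M$ and $0\le s<d$ represent the integer matrices of determinant $M$ modulo left multiplication by $\mathrm{SL}_2(\mathbb Z)$. We call this set $\mathcal R_M$.

For $\beta\in\prod_{p\mid M}(\mathbb F_p\cup\{\infty\})$, let $e$ be the product of the primes with $\beta_p=\infty$, and let $d=M/e$. By (2),
$$F_\beta:=\Phi(\otimes\hat v_{\beta_p})=\Big(\frac de\Big)d^{-k}\sum_{e^2n\equiv\beta_p\ (p)\text{ for all }p\mid d}a(n)\,q^{e^2n/M}.\tag{3}$$

For a sign pattern $\sigma=(\sigma_p)_{p\mid M}$, put $\sigma(d)=\prod_{p\mid d}\sigma_p$ and
$$S_\sigma=\{n\in S:\chi_p(n)=\sigma_p\text{ for all }p\mid M\}.$$

**Lemma 7.** *(a) If $\chi_p(bb')=-1$, then $\hat v_{b'}$ does not occur in $\hat v_b\gamma$ for any $\gamma\in\mathrm{SL}_2(\mathbb F_p)$.*

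*(b) If $S_\sigma=\emptyset$, then*
$$h_\sigma=\sum_{ed=M}\sigma(d)\,d^{1/2-k}\sum_na(dn)q^{en}$$
*reduces to zero.*

For the partition function, relations of type (b) appear in [ABR].

*Proof.* We have $v_0w=v_\infty$, and $v_sw=\chi_p(s)v_{-1/s}$ for $s\neq0$. Thus, for $b\neq0$,
$$p\,\hat v_bw=\hat v_\infty+\chi_p(b)g_p\hat v_0+\sum_{b'\ne0}K(b,b')\hat v_{b'},\tag{4}$$
where $g_p=\chi_p(M/p)\sqrt p$ is a Gauss sum and
$$K(b,b')=\sum_{s\ne0}\chi_p(s)\psi_p(-bs-b'/s).$$
The substitution $s\mapsto b'/(bs)$ shows that $K(b,b')=0$ when $\chi_p(bb')=-1$. Upper triangular matrices fix the line of $\hat v_\infty$ and send $\hat v_b$ to a multiple of some $\hat v_{u^2b}$. The Bruhat decomposition now gives (a).

By (QP), the vectors whose image under $\Phi$ reduces to zero form a submodule for $\prod_p\mathrm{SL}_2(\mathbb F_p)$. If $S_\sigma=\emptyset$, it contains every $\otimes\hat v_{b_p}$ with $\chi_p(b_p)=\sigma_p$. Applying (4) one prime at a time, it contains $\otimes(\hat v_\infty+\sigma_pg_p\hat v_0)$. Quadratic reciprocity gives $\prod_{p\mid d}g_p=(\frac de)\sqrt d$. So by (3), this vector maps to $h_\sigma$. ∎

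## 4. All sign patterns occur

**Proposition 8.** *For every large $y$ there is a set $\mathcal P$ of $\gg y/\log y$ primes $p\equiv1\pmod N$ in $(y,2y]$ such that $S_\sigma\ne\emptyset$ for every $\sigma\in\{\pm1\}^{\mathcal P}$.*

*Proof.* In both cases below, $M$ denotes the product of the primes in $\mathcal P$.

**Case 1: $\operatorname{ord}(f|\gamma)<0$ for some good $\gamma$.** Let $\mathcal P$ consist of all primes $p\equiv1\pmod N$ in $(y,2y]$. Let $-\rho$ be the least value of $\operatorname{ord}(f|\gamma)$ over good $\gamma$, attained at $\gamma_0$. After multiplying on the left by an element of $\Gamma(N)$, we may assume $\gamma_0\equiv1\pmod M$. Put $\alpha_0=\operatorname{diag}(M,1)$. The matrix $\gamma=\alpha_0^{-1}\gamma_0\alpha_0$ is good.

The form $h_\sigma$ is a combination of the $f\circ\alpha$, $\alpha\in\mathcal R_M$, with unit coefficients. Apply (1), with $\alpha\mapsto\alpha'$ a permutation of $\mathcal R_M$. This permutation fixes $\alpha_0$. The term $\alpha_0$ of $h_\sigma|\gamma$ has order $-\rho M$, and every other term has larger order. Hence $\bar h_\sigma\ne0$ by (QP), and Lemma 7(b) gives $S_\sigma\neq\emptyset$.

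**Case 2: $\operatorname{ord}(f|\gamma)\ge0$ for every good $\gamma$.** Let $\mathcal M$ be the module of integral weakly holomorphic forms of weight $k$ on $\Gamma$ that satisfy this condition and (N2).

We claim that the reduction of $\mathcal M$ is finite-dimensional. Let $g\in\mathcal M$ with $\bar g\ne0$, and let $\iota=[\mathrm{SL}_2(\mathbb Z):\Gamma]$. Multiply the forms $(g|\gamma)^{24}$ over $\gamma\in\Gamma\backslash\mathrm{SL}_2(\mathbb Z)$, scaling each bad factor to be integral with nonzero reduction. Every factor has finite nonnegative order. The product is $\Delta^{2k\iota}$ times a polynomial in $j$. Therefore $\operatorname{ord}g\le k\iota/12$, which proves the claim.

By (1), the Hecke operators $T(p^2)$ with $p\equiv1\pmod N$ preserve $\mathcal M$. Write $T_p$ for their reductions and $a_n$ for the $n$th coefficient. Since $p\equiv1\pmod{4\ell}$,
$$a_n(T_pg)=a_{p^2n}(g)+\chi_p(n)a_n(g)+a_{n/p^2}(g).\tag{5}$$
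Let $\mathcal H$ be the finite-dimensional $\mathbb F$-space generated by $\bar f$ under these commuting operators. The algebra they generate on $\mathcal H$ is generated by finitely many of them. We take $y$ larger than the corresponding primes.

The supports of the elements of some generalized eigenspace $\mathcal H'\subset\mathcal H$ together meet infinitely many square classes. Let $\mu_p$ be the eigenvalue of $T_p$ on $\mathcal H'$. Choose nonzero $n_1,n_2$ such that $a_{n_1}$ and $a_{n_2}$ are nonzero on $\mathcal H'$ and $\sqrt{n_1n_2}\notin\mathbb Q(\mathbf e(1/N))$.

There are $\gg y/\log y$ primes $p\equiv1\pmod N$ in $(y,2y]$ with $\chi_p(n_1n_2)=-1$. Since $\ell$ is odd, each has $\mu_p\ne2\chi_p(n_i)$ for at least one $i$. So for some $n\in\{n_1,n_2\}$, at least half of them satisfy $\mu_p\ne2\chi_p(n)$. Let $\mathcal P$ be the set of these primes.

Suppose $S_\sigma=\emptyset$. Define $U_p$ by $a_m(U_pg)=a_{p^2m}(g)$, and put $Z=\prod_{p\in\mathcal P}(1+\sigma_pU_p)$. The coefficients of $q^{Mm}$ in Lemma 7(b) show that $Z\bar f=0$. As $Z$ commutes with $T_{p'}$ for $p'\notin\mathcal P$, it kills all of $\mathcal H$.

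Choose any $i_p\in\{0,1\}$ for $p\in\mathcal P$. By (5), the coefficient of $Zg$ at $n\prod p^{2i_p}$ is $a_n\big(\prod_pQ_{p,i_p}(T_p)g\big)$, where, with $\chi=\chi_p(n)$,
$$Q_{p,0}(z)=1+\sigma_p(z-\chi),\qquad Q_{p,1}(z)=z-\chi+\sigma_p(z^2-\chi z-1).$$
If $Q_{p,0}(\mu_p)=0$, then $\mu_p=\chi-\sigma_p$ and $Q_{p,1}(\mu_p)=-\chi-\sigma_p$. So both values vanish only if $\mu_p=2\chi$, which we have excluded.

We can therefore choose the $i_p$ so that $\prod_pQ_{p,i_p}(T_p)$ is invertible on $\mathcal H'$. Then $a_n$ vanishes on $\mathcal H'$, a contradiction. ∎

## 5. The determinant argument

Let $L$ be a product of $r$ primes from $\mathcal P$, with $\log L\asymp y$ and $y$ large. If $f$ is holomorphic at the cusps, put $\delta=0$ and $E=1$. Otherwise put $\delta=1$, and let $E$ be the power of $\ell$ with $L\le E<\ell L$.

**Proposition 9.** *Put $X_L=2^{-r}L^2E^2(\log L)^9$. Then*
$$S(X_L)\ge LE\exp\big(-O((\log\log L)^2)\big).$$

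In Steps 1–5 we fix a sign pattern $\sigma$ on the primes dividing $L$. All estimates are uniform in $\sigma$.

### Step 1. A balanced set of initial terms

Choose $n_\sigma\in S_\sigma$. Let $\mathcal B$ be the set of residues modulo $L$ with pattern $\sigma$, and let
$$\mathcal C=\{u^2n_\sigma\bmod E:u\equiv1\bmod N\}.$$
Since $\sum_{p\mid L}1/p=o(1)$, and by (N1),
$$m_1:=|\mathcal B|=\prod_{p\mid L}\frac{p-1}2\asymp2^{-r}L,\qquad m_2:=|\mathcal C|\asymp E.$$
For $b\in\mathcal B$ and $c\in\mathcal C$ define the *cell*
$$S_{b,c}=\{n\in S:n\equiv b\bmod L,\ n\equiv c\bmod E\}.$$
By Lemma 5 and the Chinese remainder theorem, each cell is nonempty, and its least element satisfies $|s_{b,c}|\le L^{O(1)}$.

Consider the convex functions
$$\varphi_{b,c}(z)=\sum_{n\in S_{b,c}}\max(z-n,0)-\frac z2\ \ge\ \frac{|z|}2-|s_{b,c}|.$$
By this lower bound, $\sum_{b,c}\varphi_{b,c}(\xi_b+\zeta_c)$ attains a minimum over real vectors $(\xi_b)$ and $(\zeta_c)$. Fix a minimizer. The value at zero is $O(1)$, so every $|\xi_b+\zeta_c|$ is at most $L^{O(1)}$. Put
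$$\mathcal A=\bigcup_{b,c}\{n\in S_{b,c}:n\le\xi_b+\zeta_c\}.$$

The right derivative in $\xi_b$ is nonnegative, so $\mathcal A$ has at least $m_2/2$ elements congruent to $b$ modulo $L$. The left derivative is nonpositive, so at most $m_2/2$ of these satisfy the defining inequality strictly. Each cell has at most one element giving equality. The same reasoning applies to $\zeta_c$. Hence:

- $|\mathcal A|\ge m_1m_2/2$;
- each class modulo $L$ contains at most $3m_2/2$ elements of $\mathcal A$;
- each class modulo $E$ contains at most $3m_1/2$ elements of $\mathcal A$.

### Step 2. Two separating primes

At most $\frac32m_2|\mathcal A|$ ordered pairs of distinct elements of $\mathcal A$ are congruent modulo $L$. Each difference has $O(\log L)$ prime factors. Average over the first $\lceil C_0m_2\log L\rceil$ primes congruent to $1$ modulo $N$ and not dividing $L$, where $C_0$ is a large constant. One of them, $P_1$, divides the difference for at most $|\mathcal A|/4$ of these pairs.

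In the same way, choose a prime $P_2\equiv1\pmod N$ with $P_2\nmid LP_1$ for the pairs congruent modulo $E$. By the prime number theorem in progressions,
$$P_1\ll E(\log L)^2,\qquad P_2\ll m_1(\log L)^2.$$

Let $\mathcal A'$ consist of the $n\in\mathcal A$ that are congruent to no other element of $\mathcal A$, either modulo $LP_1$ or modulo $EP_2$. Put $T=|\mathcal A'|$ and $M=LP_1P_2$. Then
$$T\ge|\mathcal A|/2\gg m_1E,\qquad M\ll Lm_1E(\log L)^4.\tag{6}$$

For $n,n'\in\mathcal A'$ put
$$G_{n,n'}=\sum_{s\equiv n\ (LP_1),\ \ s\equiv n'\ (EP_2)}\overline{a(s)}\,q^{s/M}.$$
Write $b(n)$ and $c(n)$ for the classes of $n$ modulo $L$ and $E$. The diagonal entry $G_{n,n}$ has order at most $(\xi_{b(n)}+\zeta_{c(n)})/M$. If $n\ne n'$, then no $s\in\mathcal A$ occurs in $G_{n,n'}$, since it would have to equal both $n$ and $n'$. That entry therefore has order greater than $(\xi_{b(n)}+\zeta_{c(n')})/M$.

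So the diagonal term of the determinant has strictly smaller order than every other term. Hence
$$\det G\ne0.\tag{7}$$

### Step 3. A nonzero modular determinant

We detect congruences modulo $E$ by divided derivatives, as in the theory of Wronskians in positive characteristic [SV]. When $E=1$, no derivatives occur. Put
$$\vartheta=q\frac d{dq},\qquad\mathcal D=x\frac d{dx}=\frac{E_4}{E_6}\vartheta,\qquad\mathcal D_i=\binom{\mathcal D}i,$$
where $E_4$ and $E_6$ are the usual Eisenstein series.

Each $\mathcal D_i$ commutes with composition by $\mathrm{SL}_2(\mathbb Z)$. On $\mathcal O((q^{1/M}))=\mathcal O((x^{1/M}))$ it multiplies $x^{s/M}$ by $\binom{s/M}i$, which lies in $\mathcal O$ because $\ell\nmid M$. So $\mathcal D_i$ preserves integrality and does not decrease $\operatorname{ord}$.

Apply §3 to $M$. Write its indices as $(\beta,\beta')$, where $\beta$ records the primes dividing $LP_1$ and $\beta'$ records $P_2$. Let $W$ be the matrix with rows $\beta$, columns $(\beta',i)$ for $0\le i<E$, and entries
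$$W_{\beta,(\beta',i)}=\mathcal D_i\big(F_{\beta,\beta'}/\theta^{2k}\big).$$
Each $n\in\mathcal A'$ determines the row $(n\bmod p)_{p\mid LP_1}$. These $T$ rows are distinct.

We claim that each column of $G$ is an $\mathbb F[[q]]$-linear combination of the columns of $\overline W$, restricted to these rows. By Lucas's theorem, the functions $\binom zi\bmod\ell$ with $i<E$ form a basis of the functions on $\mathbb Z/E$. So, modulo $\lambda$, selecting the terms $q^{s/M}$ with $s$ in a given class modulo $E$ is a linear combination of the operators $\binom\vartheta i$ with $i<E$.

Next write $x(q(1+z))=x(q)(1+z')$, where $z'\in z\mathbb Z[[q,z]]$. For any series $g$, Taylor's formula gives
$$\sum_iz^i\binom\vartheta i(\theta^{2k}g)=\theta^{2k}\big(q(1+z)\big)\sum_i(z')^i\,\mathcal D_ig.$$
Thus $\binom\vartheta i(\theta^{2k}g)$ is a combination of $\mathcal D_0g,\dots,\mathcal D_ig$ with coefficients in $\mathbb Z[[q]]$ independent of $g$. Together with (3), this proves the claim.

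By (7), some $T\times T$ minor $\Omega$ of $W$ on these rows satisfies $\bar\Omega\ne0$.

### Step 4. Counting poles

The minor $\Omega$ is a modular function on $\Gamma\cap\Gamma(M)$. In the upper half-plane its poles lie at zeros of $E_6$. They have order at most $2TE$, because each application of $\mathcal D$ raises a pole order by at most two.

To treat the cusps, change the row and column bases from the $\hat v$ back to the $v$. By (2) and the Cauchy–Binet formula, $\Omega$ is a linear combination of products
$$\prod_{j=1}^T\mathcal D_{i_j}\big((f\circ\alpha_j)/\theta^{2k}\big)$$
in which the $\alpha_j\in\mathcal R_M$ are *distinct*.

Compose with any element of $\mathrm{SL}_2(\mathbb Z)$ and use (1). The $j$th factor has a pole of order $O(1+\delta e_j'/d_j')$, measured in $q$, where $e_j',d_j'$ are the diagonal entries of $\alpha_j'\in\mathcal R_M$. Here we use that $\mathcal D$ does not increase pole orders at cusps. The $\alpha'_j$ are again distinct, so
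$$\sum_j e_j'/d_j'\le\sum_{e\mid M}e\ll M.$$
Every translate of $\Omega$ therefore has a pole of order $O(T+\delta M)$ in $q$ at $i\infty$.

Now form the product of the $\Omega\circ\gamma$ over $\gamma\in(\Gamma\cap\Gamma(M))\backslash\Gamma$. It is a modular function on $\Gamma$ of degree
$$\ll|\mathrm{SL}_2(\mathbb Z/M)|\,(TE+\delta M).$$
By (QP), applied to $E_6^{2TE}\Omega$, every factor is integral with nonzero reduction. Lemma 4 then gives some $\gamma\in\Gamma$ with
$$\operatorname{ord}(\Omega\circ\gamma)\le O(TE+\delta M).\tag{8}$$

### Step 5. Extracting small elements of $S$

Call a row $\beta$ *compatible* if, for each $p\mid L$, either $\beta_p\in\{0,\infty\}$ or $\chi_p(\beta_p)=\sigma_p$. By Lemma 7(a) and the Cauchy–Binet formula, $\Omega\circ\gamma$ is an $\mathcal O$-linear combination of $T\times T$ minors of $W$ with compatible rows.

Some term of one of these minors satisfies the bound (8). So there are $T$ distinct compatible rows $\beta^{(j)}$, and indices $\beta'^{(j)}$, with
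$$\sum_j\operatorname{ord}F_{\beta^{(j)},\beta'^{(j)}}\le O(TE+\delta M).$$
By (3), the $j$th order is $e_j^2n_j/M$, where $n_j\in S$ and $e_j\mid M$ is the product of the primes with index $\infty$. The pair $(e_j,n_j)$ determines the row, so these pairs are distinct.

The set $S$ has finitely many negative elements, and none if $\delta=0$. Hence the negative numbers among the $e_j^2n_j$ have total size $\ll\delta\sum_{e\mid M}e^2\ll\delta M^2$. The positive ones therefore sum to $O(MTE+\delta M^2)$.

By (6) and $\delta L\le E$,
$$ME+\delta M^2/T\ll Lm_1E^2(\log L)^8=o(X_L).$$
Thus $n_j\le X_L$ for at least $T/2$ indices $j$.

Call $p\mid L$ *exceptional* for a row $\beta$ if $\beta_p\in\{0,\infty\}$. Put $\kappa=\lceil\log\log L\rceil$ and $\epsilon=\sum_{p\mid L}4/(p-1)=o(1)$. The number of compatible rows with at least $\kappa$ exceptional primes is at most
$$(P_1+1)\,m_1\sum_{i\ge\kappa}\epsilon^i\ll m_1E/\log L=o(T).$$
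So at least $T/4$ indices $j$ have $n_j\le X_L$ and fewer than $\kappa$ exceptional primes. We retain these indices.

### Step 6. Summing over patterns

Letting $\sigma$ vary, we retain $\gg2^rm_1E\gg LE$ pairs $(\sigma,j)$. It remains to bound how many of them give the same integer $n_j=n$.

Record the exceptional primes of the row. For each of them, record $\sigma_p$ and whether $\beta_p$ is $0$ or $\infty$. Also record whether $P_1$ and $P_2$ divide $e_j$. The number of possible records is at most
$$4(4r+1)^\kappa=\exp\big(O((\log\log L)^2)\big).$$
At every other prime $p\mid L$ we have $\sigma_p=\chi_p(n)$, by (3). So $n$ and the record determine $\sigma$, then $P_1,P_2$ and $e_j$, and finally $j$. This proves Proposition 9. ∎

## 6. Proof of Theorem 2

The last assertion of the theorem is Lemma 6.

**Part (ii).** Take $y=C_1\log X$, with $C_1$ so large that the product of the primes in $\mathcal P$ exceeds $X$. Start with $L$ equal to this product, and remove primes one at a time until $X_L\le X$. Each removal changes $X_L$ by a factor $y^{O(1)}$, so $X_L\ge X/(\log X)^{O(1)}$. Proposition 9 gives
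$$S(X)\ge\sqrt X\;2^{r/2}\exp\big(-O((\log\log X)^2)\big).$$
Here $r\sim\log L/\log\log X$. Moreover $\log L\sim\frac12\log X$ if $\delta=0$, and $\log L\sim\frac14\log X$ if $\delta=1$. This gives the exponents $1/4$ and $1/8$.

**Part (i).** The upper bound is clear. The lower bound uses two results of [BGS], combined as in their treatment of exceptional discriminants.

- By [BGS, §2.2], there are an integer $u\ge1$ and a set of primes $p$ of positive density for which $up=n+m^2$ with $n\in S$ and $m\in\mathbb Z$.
- By the sieve bound in [BGS, §3], for each $1\le n\le X$ the number of primes with $up=n+m^2\le X$ is
$$\ll\frac{\sqrt X}{\log X}\prod_{p\le X^{1/4}}\Big(1-\frac1p\Big(\frac{-4n}p\Big)\Big).$$

The finitely many $n\le0$ account for $O(\sqrt X)$ primes. Every positive $n\in S$ is $n_ie^2$ with $n_i$ in a fixed finite set, so the product above is $O(e/\varphi(e))$, where $\varphi$ is Euler's function. Since $e/\varphi(e)$ has bounded mean square, the Cauchy–Schwarz inequality gives
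$$\frac X{\log X}\ll\frac{\sqrt X}{\log X}\,S(X)^{1/2}X^{1/4}.$$
Hence $S(X)\gg\sqrt X$. ∎

## 7. Proof of Theorem 1

Let $\Sigma$ be the set of primes with prescribed splitting type, and restrict $\mathcal F$ accordingly. Let $D_0$ be the discriminant of the given field. If $\Sigma=\emptyset$, take $D_0=-4$.

Choose an odd prime $p_0$ that is inert in $\mathbb Q(\sqrt{D_0})$ and split in $\mathbb Q(\sqrt{-\ell})$. Choose $R$ such that $-n\equiv D_0\pmod R$ implies $-n\in D_0\mathbb Q_p^{\times2}$ for all $p\in\Sigma\cup\{p_0\}$. With $H$ the Hurwitz class number, put
$$f=12\sum_{n\equiv-D_0\ (R)}H(n)q^n\in\mathbb Z[[q]].$$

By Zagier [Z], $\sum H(n)q^n$ becomes modular of weight $3/2$ on $\Gamma_0(4)$ after adding nonholomorphic terms with Fourier indices $-m^2$. The condition at $p_0$ excludes these indices. The calculation in Lemma 5 therefore shows that $f$ is modular on $\Gamma_1(4R^2)$. It is holomorphic at the cusps because its coefficients grow polynomially.

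For fundamental $D<0$ we have $h(D)/H(|D|)\in\{1,2,3\}$ and
$$H(|D|e^2)=H(|D|)\sum_{d\mid e}\mu(d)\Big(\frac Dd\Big)\sigma_1(e/d),\tag{9}$$
where $\sigma_1$ is the sum-of-divisors function. Thus $|D_0|\in S$. Also, every element of $S$ is $|D|e^2$ with $D\in\mathcal F$ and $\mathbb Q(\sqrt D)\ne\mathbb Q(\sqrt{-\ell})$.

For such $D$, the field $\mathbb Q(\sqrt D)$ is not contained in the $\ell$th cyclotomic field. So the primes $p\equiv-2\pmod\ell$ with $(\frac Dp)=-1$ have positive density. Almost every integer $e$ is divisible exactly once by at least one of them. In that case the sum in (9) has the factor $p+2\equiv0\pmod\ell$.

Each square class therefore contributes $o(\sqrt X)$ to $S(X)$. This excludes case (i) of Theorem 2. Case (ii) gives
$$\sqrt X\,\mathcal L(X)^{1/4-o(1)}\le S(X)\le\sqrt X\sum_{D\in\mathcal F,\ |D|\le X}|D|^{-1/2},$$
which is (a).

If (b) failed for some $\varepsilon\in(0,1/4)$, dyadic summation would bound the last sum by $O(\mathcal L(X)^{1/4-\varepsilon}\log X)$. This contradicts (a).

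For (c), let $D\in\mathcal F$ and let $p\not\equiv0,\pm1\pmod\ell$ be prime. The class number $h(Dp^2)$ divides $h(D)\big(p-(\frac Dp)\big)$, so it is prime to $\ell$. Counting $D$ itself and these $Dp^2$, each $D\in\mathcal F$ with $|D|\le X$ supplies $\gg\sqrt{X/|D|}/\log X$ discriminants in $[-X,0)$. Summing over $D$ and applying (a) proves (c). ∎

## References

[ABR] S. Ahlgren, O. Beckwith, M. Raum, *Scarcity of congruences for the partition function*, arXiv:2006.07645.

[Be] O. Beckwith, *Indivisibility of class numbers of imaginary quadratic fields*, Res. Math. Sci. 4 (2017).

[BGS] J. Bellaïche, B. Green, K. Soundararajan, *Non-zero coefficients of half-integral weight modular forms mod ℓ*, Res. Math. Sci. 5 (2018); arXiv:1704.07440.

[Br] J. H. Bruinier, *Nonvanishing modulo ℓ of Fourier coefficients of half-integral weight modular forms*, Duke Math. J. 98 (1999).

[BRR] O. Beckwith, M. Raum, O. K. Richter, *Imaginary quadratic fields with ℓ-torsion-free class groups and specified split primes*, arXiv:2305.19272.

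[CDM] M. C. N. Cheng, J. F. R. Duncan, M. H. Mertens, *Class numbers, cyclic simple groups and arithmetic*, arXiv preprint (2022).

[DH] H. Davenport, H. Heilbronn, *On the density of discriminants of cubic fields II*, Proc. Roy. Soc. London A 322 (1971).

[DR] P. Deligne, M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349 (1973).

[Ho] T. Hoàng, *Relative class numbers of CM extensions: valuation bounds and indivisibility*, arXiv:2611.36495.

[KO] W. Kohnen, K. Ono, *Indivisibility of class numbers of imaginary quadratic fields and orders of Tate–Shafarevich groups of elliptic curves with complex multiplication*, Invent. Math. 135 (1999).

[Ra] C.-S. Radu, *A proof of Subbarao's conjecture*, J. reine angew. Math. 672 (2012).

[Sh] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973).

[St] J. Sturm, *On the congruence of modular forms*, Lecture Notes in Math. 1240 (1987).

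[SV] K.-O. Stöhr, J. F. Voloch, *Weierstrass points and curves over finite fields*, Proc. London Math. Soc. 52 (1986).

[Tr] S. Treneer, *Congruences for the coefficients of weakly holomorphic modular forms*, Proc. London Math. Soc. 93 (2006).

[Wa] L. Wang, *New lower bounds for even and odd values of the partition function*, arXiv:2611.10899.

[Wi] A. Wiles, *On class groups of imaginary quadratic fields*, J. London Math. Soc. 92 (2015).

[Z] D. Zagier, *Nombres de classes et formes modulaires de poids 3/2*, C. R. Acad. Sci. Paris 281 (1975).
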